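\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\tr}{\mathfrak{t}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ve}{\varepsilon}
\newcommand{\bn}{\bar\nabla}
\newcommand{\bp}{\bar\partial}

\begin{document}

\title{\bf The Donaldson--Uhlenbeck--Yau Theorem for Noncommutative Complex Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a holomorphic vector bundle on a noncommutative complex torus, of any dimension and with any deformation matrix, has a {\it Hermitian--Einstein metric} if and only if it is {\it polystable}. The unknown metric is treated as a noncommutative Weyl factor, and its curvature is controlled by explicit functions of its {\it modular operator}. Stability is tested on holomorphic projections of finite Dirichlet energy. On noncommutative complex surfaces with badly approximable deformation matrix we show that these projections are smooth. There stability is an algebraic condition, and every holomorphic bundle is a finite iterated extension of instanton bundles.
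\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we solve the existence problem for {\it Hermitian--Einstein metrics} on noncommutative complex tori. The data are a finite projective module $\cE$ over the smooth algebra $A_\Theta^\infty$ of a noncommutative $2n$-torus, and a holomorphic structure on $\cE$. One asks for a Hermitian metric whose Chern connection has scalar mean curvature. On a compact K\"ahler manifold such a metric exists exactly when the bundle is polystable, by the theorems of Narasimhan--Seshadri \cite{NS}, Donaldson \cite{Do} and Uhlenbeck--Yau \cite{UY}. We obtain the same answer for all $n$ and all $\Theta$ (Theorem \ref{main} below), together with a Bogomolov inequality (Corollary \ref{bog}).

The case $n=1$ is well understood. Connes and Rieffel \cite{CR} showed that the Yang--Mills minima on an irrational two torus are the connections of constant curvature. Following \cite{PS}, Polishchuk \cite{Po} proved that every holomorphic bundle there is an iterated extension of standard bundles, which carry such connections. For $n\geq2$, holomorphic bundles were studied in \cite{Sc,Ka,Bl}, and instantons on noncommutative four tori in \cite{ANS}. As far as we know, no general existence theorem was available for $n\geq 2$, where Hermitian--Einstein connections need not have constant curvature. For other nonlinear equations on noncommutative tori see \cite{Ro,YY}.

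Our subobjects are the holomorphic projections with square integrable first derivatives. Their ranks are real numbers, and their degrees are given by Connes' cyclic cocycle. For $\Theta=0$ they are the saturated coherent subsheaves, by the regularity theorem of \cite{UY}. We prove a stronger regularity theorem when $n=2$ and $\Theta$ is badly approximable, as it is for a product of two real quadratic two tori: {\it every such projection is smooth}. This gives a two dimensional analogue of Polishchuk's theorem (Theorem \ref{surf}), a statement which is false on ordinary abelian surfaces. For general $n$ and $\Theta$ we do not give an algebraic description of the subobjects.

The method has a step in common with the computation of the scalar curvature of the noncommutative two torus by Fathizadeh and Khalkhali \cite{FK} and by Connes and Moscovici \cite{CM}, which builds on \cite{CT} (see \cite{CK} for a survey). In that computation the Weyl factor $k=e^{h/2}$ does not commute with its derivatives. One moves it past them by means of the {\it modular operator} $\Delta(x)=e^{-h}xe^h$, and the curvature becomes a sum of explicit functions of $\Delta$ applied to derivatives of $h$. Lesch and Moscovici \cite{LM} observed that a Weyl factor can also be read as a Hermitian metric on a module. We use the same rearrangement to solve a curvature equation. Elementary inequalities for a single function of two variables bound $h$, and when no bound holds they produce the destabilizing projection.

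The continuity path is that of \cite{UY}, started as in \cite{LT}. Testing the equation against functions of $h$ goes back to \cite{UY,Si}. The classical proofs work with eigenvalues at a point, and they use the fact that ranks are integers. Here there are no points, and $h$ may have continuous spectrum. We therefore estimate derivatives by a maximum principle for states, and we cut the spectrum of $h$ along long intervals of small spectral measure.

Section \ref{prel} fixes the notation, and Section \ref{stab} defines stability. In Section \ref{comp} we express the mean curvature through the modular operator and carry out the continuity method. Section \ref{reg} deals with the smoothness of subbundles, and the theorems are assembled in Section \ref{results}. An inequality for trigonometric polynomials is proved in the Appendix.

\section{Preliminaries}\label{prel}

\subsection{Noncommutative complex tori.}

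Let $\Theta$ be a real antisymmetric $2n\times2n$ matrix. The $C^*$-algebra $A_\Theta$ is generated by unitaries $U^l$, $l\in\mathbb Z^{2n}$, with
\[U^lU^{l'}=e^{\pi i\,l\cdot\Theta l'}U^{l+l'}.\]
The group $\mathbb R^{2n}$ acts by $\alpha_v(U^l)=e^{iv\cdot l}U^l$, and $A_\Theta^\infty$ is the algebra of smooth elements. The zeroth Fourier coefficient is a faithful trace $\tr$. We extend $\alpha$ and $\tr$ to $m\times m$ matrices, using the unnormalized matrix trace. The operator norm is denoted by $\|\cdot\|$, and $\|x\|_p=\tr(|x|^p)^{1/p}$.

We fix a real linear isomorphism $\mathbb C^n\simeq\mathbb R^{2n}$, which is a flat K\"ahler structure. The vector fields $\partial/\partial z_j$ and $\partial/\partial\bar z_j$ give commuting derivations $\partial_j$ and $\bp_j$, with $(\partial_jx)^*=\bp_j(x^*)$. The flat Laplacian is $\triangle=-\sum_j\partial_j\bp_j$. We call $\Theta$ {\it badly approximable} if, for some $c>0$,
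\[\operatorname{dist}(\Theta l,\mathbb Z^{2n})\geq c/|l|\qquad\text{for all } l\in\mathbb Z^{2n}\setminus\{0\}.\]

\subsection{Function spaces.}\label{spaces}

We need three standard families of spaces of $m\times m$ matrices (cf.\ \cite{XXY}).

The Sobolev space $W^s$ has the norm $(\sum_l(1+|l|^2)^s|\hat x(l)|^2)^{1/2}$. The inclusion $W^1\subset L^2$ is compact. The Hausdorff--Young and H\"older inequalities give $W^1\subset L^{2\beta}$ for some $\beta>1$.

Let $\cM$ be the von Neumann algebra generated by $M_m(A_\Theta)$ in $L^2$, and put $\cM^1=\cM\cap W^1$. An element $x\in\cM$ lies in $\cM^1$ if and only if $\|\alpha_v(x)-x\|_2=O(|v|)$. Hence $\cM^1$ is a $*$-algebra on which the Leibniz rule holds, and it contains the inverses of those of its elements that are invertible in $\cM$.

The H\"older algebra $C^{a,1/2}$, for $a=0,1,2,\dots$, consists of the $x\in M_m(A_\Theta)$ such that $v\mapsto\alpha_v(x)$ is of class $C^{a,1/2}$ in norm. Apply continuous linear functionals to this map and use the scalar Schauder estimates. One finds that $1+\triangle:C^{a+2,1/2}\to C^{a,1/2}$ is an isomorphism, and that
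\begin{equation}\label{schauder}
\|x\|_{C^{1,1/2}}\leq C\|(1+\triangle)x\|.
\end{equation}
The inclusion $C^{a+1,1/2}\subset C^{a,1/2}$ is compact, since it is a norm limit of Fej\'er means, which have finite rank.

\subsection{Holomorphic bundles and Weyl factors.}

Let $\cE=e(A_\Theta^\infty)^m$, where $e$ is a nonzero smooth projection. Its endomorphism algebra is $\cB=eM_m(A_\Theta^\infty)e$, and we write $1$ for the unit $e$ of $\cB$. A {\it holomorphic structure} on $\cE$ consists of linear operators $\bn_1,\dots,\bn_n$ with
\[\bn_j(\xi a)=\bn_j(\xi)a+\xi\,\bp_j(a),\qquad[\bn_i,\bn_j]\in\mathbb C\cdot1.\]
The usual definition asks that the commutators vanish. Allowing scalars costs nothing, and it includes all connections of constant curvature.

Adding the Grassmann connection on the complementary module, we can write $\bn_j=\bp_j+b_j$, where $b_j\in M_m(A_\Theta^\infty)$ and $\bp_j+b_j$ commutes with $e$. The Chern connection of the metric $\xi^*\eta$ has $(1,0)$-part $\nabla_j=\partial_j-b_j^*$. The derivations
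\[D_j=[\nabla_j,\,\cdot\,],\qquad\bar D_j=[\bn_j,\,\cdot\,]\]
preserve $\cB$, have traceless values, and satisfy $(D_jx)^*=\bar D_j(x^*)$. We write $\|Dx\|_2^2=\sum_j\|D_jx\|_2^2$. The curvature and the {\it mean curvature} are
\[F_{i\bar j}=[\nabla_i,\bn_j]=F_{j\bar i}^*,\qquad K=\sum_jF_{j\bar j}.\]

Every Hermitian metric on $\cE$ has the form $\xi^*H\eta$, with
\[H=k^2=e^h,\qquad h=h^*\in\cB.\]
Its Chern connection has $(1,0)$-part $\nabla_j^H=H^{-1}\nabla_jH=\nabla_j+\Gamma_j$, where $\Gamma_j=H^{-1}D_jH$. We put $D_j^H=[\nabla_j^H,\,\cdot\,]$. The curvature and mean curvature become
\begin{equation}\label{KH}
F^H_{i\bar j}=F_{i\bar j}-\bar D_j\Gamma_i,\qquad K_H=K-\sum_j\bar D_j\Gamma_j.
\end{equation}
The metric $H$ is {\it Hermitian--Einstein} if $K_H$ is a scalar. For $n=2$ this says that the selfdual part of the curvature is scalar, which is the instanton equation of \cite{ANS}.

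The Weyl factor $k$ identifies $(\cE,\bn,H)$ with $(\cE,\bn',1)$, where
\begin{equation}\label{gauge}
\bn_j'=k\bn_jk^{-1},\qquad\nabla_j'=k\nabla_j^Hk^{-1},\qquad K'=kK_Hk^{-1}.
\end{equation}
In particular $K'$ and $HK_H$ are selfadjoint.

\section{Stability}\label{stab}

\subsection{Rank and degree.}

For $x,y,z\in\cM^1$ put
\[Q(y,z)=\sum_j(\partial_jy\,\bp_jz-\bp_jy\,\partial_jz),\qquad\phi(x,y,z)=\tr(x\,Q(y,z)).\]
By the Leibniz rule, $\phi(x,y,z)-\phi(z,x,y)=-\tr(Q(zx,y))$, and this vanishes by Parseval's identity. So $\phi$ is cyclic. It extends to $\cM^1$ the cyclic cocycle of \cite{Co} associated with the K\"ahler form. For a nonzero idempotent $q\in\cM^1$ we define
\[\rk q=\tr(q),\qquad\deg q=\phi(q,q,q),\qquad\mu(q)=\deg q/\rk q.\]
We write $r=\rk e$ and $\mu=\mu(e)$. On smooth projections, rank and degree are pairings with $K_0(A_\Theta^\infty)$, so they are additive.

\begin{lemma}\label{CW}
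Rank and degree are constant along $C^1$ paths of idempotents in $\cM^1$. For every idempotent $q\in e\cM^1e$,
\begin{equation}\label{cw}
\deg q=\tr(qK)+\sum_j\tr(q[D_jq,\bar D_jq]).
\end{equation}
\end{lemma}

\begin{proof}
Any derivative of $q$ is off-diagonal with respect to $q$, so a product of two derivatives is diagonal. Hence $\tr(\dot q)=0$, and by cyclicity $\frac d{dt}\deg q=3\,\tr(\dot q\,Q(q,q))=0$.

Next consider the right side of \eqref{cw} for the connection $\partial_j+ta_j$, $\bp_j+tb_j$ on the free module, where $a_j=-b_j^*$. At $t=0$ it equals $\deg q$. Its derivative in $t$ is
\[\sum_j\tr\Big(q(D_jb_j-\bar D_ja_j)+q\big[[a_j,q],\bar D_jq\big]+q\big[D_jq,[b_j,q]\big]\Big),\]
where $D_j$ and $\bar D_j$ now depend on $t$. Since $[q,[q,w]]=w$ for off-diagonal $w$, the last two terms have traces $-\tr(a_j\bar D_jq)$ and $\tr(b_jD_jq)$. The derivative is therefore $\sum_j\tr(D_j(qb_j)-\bar D_j(qa_j))=0$.
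\end{proof}

Taking $q=e$ and using \eqref{KH}, we get $\tr(K_H)=\tr(K)=\mu r$. So the Hermitian--Einstein equation is $K_H=\mu$.

\subsection{Weak subbundles.}

\begin{definition}
A {\rm weak subbundle} of $\cE$ is an idempotent $q\in e\cM^1e$ such that $(1-q)\bar D_jq=0$ for all $j$. It is {\rm proper} if $q\neq0,1$. The bundle $\cE$ is {\rm stable} if $\mu(q)<\mu$ for all proper weak subbundles, and {\rm semistable} if $\mu(q)\leq\mu$ for all of them. It is {\rm polystable} if it is a finite direct sum of stable holomorphic bundles of the same slope.
\end{definition}

No metric enters this definition. The map $q\mapsto kqk^{-1}$ takes the weak subbundles of $\bn$ to those of $\bn'$. It preserves rank and degree, by Lemma \ref{CW} applied to the path $k^tqk^{-t}$. A smooth idempotent $q$ is a weak subbundle exactly when the direct summand $q\cE$ is invariant under all $\bn_j$. We then call $q\cE$ a {\it holomorphic subbundle}.

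\begin{proposition}\label{orth}
The orthogonal projection $p$ onto the range of a weak subbundle $q$ is a weak subbundle of the same rank and degree, and
\begin{equation}\label{deg}
\deg p=\tr(pK)-\|Dp\|_2^2.
\end{equation}
\end{proposition}

\begin{proof}
We have $p(q+q^*-1)=q$ and $(q+q^*-1)^2=1+(q-q^*)(q-q^*)^*$. Thus $p=q(q+q^*-1)^{-1}$ lies in $\cM^1$. The segment from $q$ to $p$ consists of idempotents, so rank and degree agree. From $p=qp$ and $(1-p)q=0$ we get
\[(1-p)\bar D_jp=(1-p)(1-q)(\bar D_jq)p=0.\]
It follows that $\bar D_jp=p\bar D_jp$ and $(\bar D_jp)p=0$. Taking the adjoint of the last identity gives $pD_jp=0$. Now \eqref{cw} reduces to \eqref{deg}.
\end{proof}

From now on weak subbundles are taken to be orthogonal projections.

\section{Computation and Estimates of the Mean Curvature}\label{comp}

\subsection{The mean curvature in terms of $\log(k)$.}

Let $\mathsf L$ and $\mathsf R$ be left and right multiplication by $h=2\log k$ on $eL^2e$. They are commuting bounded selfadjoint operators, and the modular operator of $H$ is $\Delta=e^{\mathsf R-\mathsf L}$. Let $\nu$ be the sum over $j$ of the joint spectral measures of $(\mathsf L,\mathsf R)$ in the vectors $D_jh$. It is a finite positive measure on $\mathbb R^2$. Difference quotients below are extended to the diagonal by continuity. The first formula of the next lemma is the rearrangement used in \cite{CT} and in \cite[Section 5]{FK}.

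\begin{lemma}\label{modular}
We have $\Gamma_j=\frac{\Delta-1}{\log\Delta}(D_jh)$. For every smooth $f:\mathbb R\to\mathbb R$,
\begin{align}
I(f):=\tr\big(f(h)(K_H-K)\big)&=\int\frac{(f(x)-f(y))(1-e^{y-x})}{(x-y)^2}\,d\nu(x,y),\label{I}\\
\|Df(h)\|_2^2&=\int\frac{(f(x)-f(y))^2}{(x-y)^2}\,d\nu(x,y).\label{E}
\end{align}
\end{lemma}

\begin{proof}
The chain rule
\[D_jf(h)=\frac{f(\mathsf L)-f(\mathsf R)}{\mathsf L-\mathsf R}(D_jh)\]
holds for exponentials by Duhamel's formula, and for general $f$ by Fourier inversion. This gives \eqref{E}. It also gives
\[\Gamma_j=e^{-\mathsf L}\,\frac{e^{\mathsf L}-e^{\mathsf R}}{\mathsf L-\mathsf R}(D_jh)=\frac{1-e^{\mathsf R-\mathsf L}}{\mathsf L-\mathsf R}(D_jh),\]
which is the first assertion. By \eqref{KH} and integration by parts, $I(f)=\sum_j\tr((D_jf(h))^*\Gamma_j)$. This is \eqref{I}.
\end{proof}

We study the perturbed equation
\begin{equation}\label{eq}
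K_H-\mu+\ve h=0,\qquad0<\ve\leq1.
\end{equation}
Constants in this section depend on $(\cE,\bn)$, but not on $\ve$ or on the solution. Multiplying \eqref{eq} by $f(h)$ and taking the trace gives
\begin{equation}\label{test}
I(f)+\ve\,\tr(hf(h))=-\tr\big(f(h)(K-\mu)\big).
\end{equation}
The choice $f=1$ shows that $\tr(h)=0$. Let $\lambda$ be the spectral measure of $h$ with respect to $\tr$. It has mass $r$ and its support is the spectrum of $h$. Since $\tr(h)=0$,
\begin{equation}\label{cheb}
\tr(hf(h))=\frac1{2r}\iint(x-y)(f(x)-f(y))\,d\lambda(x)\,d\lambda(y).
\end{equation}
So both terms on the left of \eqref{test} are nonnegative when $f$ is nondecreasing. We denote the extreme points of the spectrum by $h_{\min}$ and $h_{\max}$, and put $\osc h=h_{\max}-h_{\min}$. Note that $\|h\|\leq\osc h$.

\subsection{Estimates for $h$.}

\begin{proposition}\label{zero}
There are $\Lambda,c_0>0$ such that every solution of \eqref{eq} satisfies $\ve\|h\|\leq\|K-\mu\|$ and
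\begin{equation}\label{mass}
\lambda\big([h_{\max}-\Lambda,h_{\max}]\big)\geq c_0,\qquad\lambda\big([h_{\min},h_{\min}+\Lambda]\big)\geq c_0.
\end{equation}
\end{proposition}

\begin{proof}
For $p\geq2$ take $f(x)=\pm e^{\pm px}$, which is increasing. By \eqref{test},
\begin{equation}\label{pth}
I(f)+\ve\,\tr(\pm he^{\pm ph})\leq\|K-\mu\|\,\tr(e^{\pm ph}).
\end{equation}
Drop $I(f)$, divide by $\tr(e^{\pm ph})$ and let $p\to\infty$. This gives the bound on $\ve\|h\|$.

Put $g(x)=e^{\pm px/2}$ and $v=|x-y|$. Then
\begin{gather*}
|f(x)-f(y)|=(g(x)-g(y))^2\coth\frac{pv}4,\\
|1-e^{y-x}|\geq\tanh\frac v2\geq\frac2p\tanh\frac{pv}4,
\end{gather*}
the last step by concavity of $\tanh$. Hence $I(f)\geq\frac2p\|Dg(h)\|_2^2$ by Lemma \ref{modular}. Now drop the second term of \eqref{pth}. For selfadjoint $x\in\cB$, the norm $\|x\|_{W^1}$ is equivalent to $\|Dx\|_2+\|x\|_2$. The inclusion $W^1\subset L^{2\beta}$, applied to $g(h)$, therefore gives
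\[\|H^{\pm1}\|_{p\beta}^p\leq Cp\,\|H^{\pm1}\|_p^p.\]
Iterating over $p=2\beta^i$ yields $\|H^{\pm1}\|^2\leq C\,\tr(H^{\pm2})$. For the upper sign this says
\[1\leq C\int e^{2(x-h_{\max})}\,d\lambda(x)\leq C\lambda\big([h_{\max}-\Lambda,h_{\max}]\big)+Cre^{-2\Lambda}.\]
Choose $\Lambda$ with $Cre^{-2\Lambda}\leq1/2$. The lower sign is treated in the same way.
\end{proof}

\subsection{Estimates for the derivatives of $h$.}

Let $D_j'$ and $\bar D_j'$ be the derivations of the unitary connection \eqref{gauge}. Writing $D_j'=\frac12(X_{2j-1}-iX_{2j})$ with $*$-derivations $X_a$, we put
\begin{equation}\label{box}
\square=\frac14\sum_aX_a^2=\sum_j\bar D_j'D_j'+\frac12[K',\,\cdot\,].
\end{equation}

\begin{lemma}\label{max}
Let $x\in\cB$ be positive, and let $\omega$ be a state on the norm closure of $\cB$ with $\omega(x)=\|x\|$. Then $\omega(\square x)\leq0$.
\end{lemma}

\begin{proof}
Each $X=X_a$ is the sum of the generator of a group $\alpha_{tv}$ and an inner derivation $[b,\,\cdot\,]$ with $b=-b^*$, and $X(e)=0$. Let $u_t$ be the unitary solution of $\dot u_t=u_t\alpha_{tv}(b)$, $u_0=1$, and put $\sigma_t(x)=u_t\alpha_{tv}(x)u_t^*$. These automorphisms fix $e$, and $\frac d{dt}\sigma_t(x)=\sigma_t(Xx)$. The function $\omega(\sigma_t(x))$ has a maximum at $t=0$. Hence $\omega(X^2x)\leq0$.
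\end{proof}

The next proof adapts the classical argument for third order estimates of Calabi type \cite{Ya}, with a state in place of a maximum point.

\begin{proposition}\label{one}
For every $\rho$ and $a$, the solutions of \eqref{eq} with $\|h\|\leq\rho$ form a bounded set in $C^{a,1/2}$.
\end{proposition}

\begin{proof}
Constants may now depend on $\rho$. Put
\[\gamma_i=k\Gamma_ik^{-1}=k^{-1}(D_iH)k^{-1},\qquad y=\sum_i\gamma_i^*\gamma_i.\]
We first bound $\|y\|$. The commutator $[\nabla_i,\nabla_j]$ is a scalar, so it equals $[\nabla_i^H,\nabla_j^H]$. This means that $D_j^H\Gamma_i=D_i\Gamma_j$. By \eqref{KH} and \eqref{eq},
\begin{equation}\label{div}
\sum_j\bar D_j\Gamma_j=K-\mu+\ve h.
\end{equation}
Since $[D_i,\bar D_j]=[F_{i\bar j},\,\cdot\,]$, we obtain
\[\sum_j\bar D_jD_j^H\Gamma_i=D_iK+\ve D_ih-\sum_j[F_{i\bar j},\Gamma_j].\]
The formula $D_ih=\int_0^\infty(H+t)^{-1}(D_iH)(H+t)^{-1}dt$ gives $\|D_ih\|\leq C\|\gamma_i\|$. Conjugation by $k$ turns $\bar D_jD_j^H$ into $\bar D_j'D_j'$, and $K'=\mu-\ve h$ is bounded. So \eqref{box} gives $\|\square\gamma_i\|\leq C(1+\|y\|^{1/2})$. Therefore
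\begin{equation}\label{b1}
\square y\geq\sum_i\big((\square\gamma_i)^*\gamma_i+\gamma_i^*\square\gamma_i\big)\geq-C_1(1+\|y\|).
\end{equation}

Next, $D_j^H(H^{-1})=-H^{-1}\Gamma_j$, and so
\[\bar D_jD_j^H(H^{-1})=H^{-1}(\bar D_jH)H^{-2}D_jH-H^{-1}\bar D_j\Gamma_j.\]
Conjugate by $k$, sum over $j$ and use \eqref{div}. This gives
\begin{equation}\label{b2}
\square(H^{-1})\geq\sum_j\gamma_j^*H^{-1}\gamma_j-C_2\geq e^{-\rho}y-C_2.
\end{equation}
Let $N=2C_1e^\rho$, and choose a state $\omega$ with $\omega(y+NH^{-1})=\|y+NH^{-1}\|$. Then $\omega(y)\geq\|y\|-Ne^\rho$. Lemma \ref{max}, \eqref{b1} and \eqref{b2} give
\[0\geq-C_1(1+\|y\|)+2C_1(\|y\|-Ne^\rho)-NC_2.\]
Thus $\|y\|$ is bounded, and so are all first derivatives of $H$.

Finally, \eqref{div} is equivalent to
\begin{equation}\label{semi}
\sum_j\bar D_jD_jH=\sum_j(\bar D_jH)H^{-1}D_jH+H(K-\mu+\ve\log H).
\end{equation}
This expresses $\triangle H$ in terms of $H$, $H^{-1}$, $\log H$ and first derivatives of $H$, with fixed smooth coefficients. By \eqref{schauder}, $H$ is bounded in $C^{1,1/2}$. If $H$ is bounded in $C^{a+1,1/2}$, then so are $H^{-1}$ and $\log H$, by the Cauchy integral formula. In that case $\triangle H$ is bounded in $C^{a,1/2}$, and $H$ is bounded in $C^{a+2,1/2}$. Induction finishes the proof.
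\end{proof}

The last step also shows that every solution of class $C^{2,1/2}$ is smooth.

\subsection{Solving the perturbed equation.}

\begin{proposition}\label{solve}
After replacing $\bn$ by an isomorphic holomorphic structure, equation \eqref{eq} has a smooth solution $h_\ve$ for every $\ve\in(0,1]$.
\end{proposition}

\begin{proof}
Put $h_1=\mu-K$, and replace $\bn_j$ by $e^{-h_1/2}\bn_je^{h_1/2}$. By \eqref{gauge}, the new mean curvature of the metric $e^{h_1}$ is $e^{-h_1/2}Ke^{h_1/2}=\mu-h_1$. So $h_1$ solves the new equation at $\ve=1$. By Propositions \ref{zero} and \ref{one}, the set of $\ve$ for which a solution exists is closed in $(0,1]$. We show that it is open.

The map $H\mapsto H(K_H-\mu+\ve\log H)$ is smooth from the positive invertible elements of $eC^{2,1/2}e$ to the selfadjoint part of $eC^{0,1/2}e$. By \eqref{semi}, its derivative is a compact perturbation of $1-\square_0$, where $\square_0$ is the operator \eqref{box} for $H=1$. On the full matrix spaces, $1-\square_0$ is a compact perturbation of $1+\triangle$, and it is injective by positivity in $L^2$. So it is invertible there. It commutes with $x\mapsto exe$ and with the involution, so it is also invertible on the spaces at hand. Hence the derivative is Fredholm of index zero.

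Suppose that a variation $\dot H$ lies in its kernel at a solution, and put $u=H^{-1}\dot H$. Then $\dot\Gamma_j=D_j^Hu$, and
\[-\sum_j\bar D_jD_j^Hu+\ve\dot h=0.\]
Multiply by $u$ and take the trace. As in Lemma \ref{modular}, $u=\frac{\Delta-1}{\log\Delta}(\dot h)$. Since $kuk^{-1}$ is selfadjoint, we obtain
\[\|D'(kuk^{-1})\|_2^2+\ve\,\tr\Big(\dot h\,\frac{\Delta-1}{\log\Delta}(\dot h)\Big)=0.\]
The operator $(\Delta-1)/\log\Delta$ is strictly positive, so $\dot h=0$. The implicit function theorem now applies.
\end{proof}

\subsection{The limit $\ve\to0$.}

\begin{proposition}\label{destab}
Let $h_i$ solve \eqref{eq} with $\ve=\ve_i$, and suppose that $\osc h_i\to\infty$. Then $\cE$ has a proper weak subbundle $q$ with
\[\deg q-\mu\rk q\geq\frac{c_0^2}r\,\liminf_i\,\ve_i\osc h_i\geq0.\]
\end{proposition}

\begin{proof}
For $h=h_i$, divide $[h_{\min}+\Lambda,h_{\max}-\Lambda]$ into $\lfloor(\osc h)^{1/2}\rfloor$ intervals of equal length. Let $J_i$ be the interior of one of them, chosen with the least spectral measure, and let $2T_i$ be its length. Then $T_i\to\infty$ and $\tr(1_{J_i}(h_i))\to0$. Choose a smooth $f_i$ with $0\leq f_i'\leq1/T_i$, equal to $0$ on the left of $J_i$ and to $1$ on its right. Put $p_i=f_i(h_i)$. By \eqref{mass} and \eqref{cheb},
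\begin{gather}
c_0\leq\tr(p_i)\leq r-c_0,\qquad\tr(p_i-p_i^2)\to0,\label{proj}\\
\tr(h_ip_i)\geq\frac{c_0^2}r(\osc h_i-2\Lambda).\label{gain}
\end{gather}

We compare the integrands of \eqref{I} and \eqref{E}, omitting the index $i$. For $x>y$, concavity gives
\[1-e^{y-x}\geq(1-e^{-T})\min\Big(1,\frac{x-y}T\Big)\geq(1-e^{-T})(f(x)-f(y)).\]
For $x<y$ we have the stronger inequality
\[e^{y-x}-1\geq y-x\geq T(f(y)-f(x)).\]
Let $\Pi_i$ be the joint spectral projection of $(\mathsf L,\mathsf R)$ on the set $\{x\leq y\}$. Then \eqref{test} yields
\begin{equation}\label{key}
\begin{split}
(1-e^{-T_i})\|Dp_i\|_2^2+(T_i-1)\sum_j\|\Pi_iD_jp_i\|_2^2&+\ve_i\tr(h_ip_i)\\
&\leq-\tr\big(p_i(K-\mu)\big).
\end{split}
\end{equation}
The right side is bounded. So $\|\Pi_iD_jp_i\|_2\to0$, and a subsequence of $p_i$ converges in $L^2$, and weakly in $W^1$, to some $p$. By \eqref{proj}, $p$ is a projection in $e\cM^1e$ different from $0$ and $1$.

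The element $(1-p_i)(D_jp_i)p_i$ is obtained by applying the function $(1-f_i(x))f_i(y)$ of $(\mathsf L,\mathsf R)$ to $D_jp_i$. The part with $x\leq y$ tends to zero in $L^2$. On the set $x>y$ the function vanishes unless $x\in J_i$. So that part has the form $1_{J_i}(h_i)Z_i$ with $Z_i$ bounded in $L^2$, and it tends to zero in $L^1$. For every smooth $a$ we have $p_ia(1-p_i)\to pa(1-p)$ in $L^2$. Pairing with $D_jp_i$ and passing to the limit, we get $(1-p)(D_jp)p=0$.

Put $q=1-p$. The adjoint of the last identity is $(1-q)(\bar D_jq)q=0$. Since $\bar D_jq$ is off-diagonal, $q$ is a weak subbundle. By \eqref{deg} and $\tr(K-\mu)=0$,
\[\deg q-\mu\rk q=-\tr(p(K-\mu))-\|Dp\|_2^2.\]
Now use \eqref{key}, \eqref{gain} and the weak lower semicontinuity of $\|Dp\|_2$. The term $2\Lambda$ in \eqref{gain} is negligible because $\osc h_i\to\infty$.
\end{proof}

\section{Smoothness of Weak Subbundles}\label{reg}

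In this section we assume that $n=1$, or that $n=2$ and $\Theta$ is badly approximable. In both cases
\begin{equation}\label{bern}
\|x\|\leq CN\|x\|_2\qquad\text{if }N\geq1\text{ and }\hat x(l)=0\text{ for }|l|>N.
\end{equation}
For $n=1$ this is the Cauchy--Schwarz inequality, and for $n=2$ it is Lemma \ref{sieve}. Thus a noncommutative four torus of this kind obeys the Bernstein inequality of real dimension two. This allows us to use the Jacobian structure of the equation, as in the two dimensional theory of harmonic maps \cite{CLMS,He}.

Write $x=\sum_{i\geq0}x_i$, where $x_0$ contains the frequencies $|l|\leq1$, and $x_i$ those with $2^{i-1}<|l|\leq2^i$.

\begin{lemma}\label{wente}
For $0\leq\sigma<1$, the map $Q$ is bounded from $W^1\times W^{1+\sigma}$ to $W^{\sigma-1}$. For $0\leq t<\min(s,2s-1)$, the product is bounded from $W^s\times W^s$ to $W^t$.
\end{lemma}

\begin{proof}
Consider $\phi(x_a,y_b,z_c)$, and let $i$ and $j$ be the least and the greatest of $a,b,c$. This number vanishes unless the two greatest indices differ by at most $2$. By cyclicity we may assume that the factor of index $i$ is differentiated. We estimate that factor in operator norm by \eqref{bern}, and get
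\[|\phi(x_a,y_b,z_c)|\leq C\,2^{2i+j}\|x_a\|_2\|y_b\|_2\|z_c\|_2.\]
Since $a+b+c\geq i+2j-2$ and $a-c\leq j-i$, the right side is at most
\[C\,2^{-(1-\sigma)(j-i)}\|x_a\|_{W^{1-\sigma}}\|y_b\|_{W^1}\|z_c\|_{W^{1+\sigma}}.\]
Sum the geometric series in $i$, and apply the Cauchy--Schwarz inequality to the two other factors. This gives
\[|\phi(x,y,z)|\leq C\|x\|_{W^{1-\sigma}}\|y\|_{W^1}\|z\|_{W^{1+\sigma}}\]
for trigonometric polynomials. The first assertion follows by duality and density.

For $i\leq j$, inequality \eqref{bern} bounds the $W^t$ norms of $x_iy_j$ and $x_jy_i$ by
\[C\,2^{(t-s)j}\,2^{(1-s)i}\|x\|_{W^s}\|y\|_{W^s}.\]
The sum over $i\leq j$ converges under the stated condition.
\end{proof}

\begin{proposition}\label{smooth}
The orthogonal projection $q$ of every weak subbundle is smooth.
\end{proposition}

\begin{proof}
In terms of the flat derivations, the relations $\bar D_jq=q\bar D_jq$ and $qD_jq=0$ read
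\[\bp_jq=q\bp_jq+v_j,\qquad q\partial_jq=w_j,\]
where $v_j=q[b_j,q]-[b_j,q]$ and $w_j=q[b_j^*,q]$ lie in $\cM^1$. For $y,z\in W^1$ one has $\sum_j(\partial_j(y\bp_jz)-\bp_j(y\partial_jz))=Q(y,z)$ in the sense of distributions. Hence
\begin{equation}\label{harm}
\triangle q+Q(q,q)=g:=-\sum_j(\partial_jv_j+\bp_jw_j)\in L^2.
\end{equation}
Write $q=q'+q''$, where $q'$ is a trigonometric polynomial and $q''$ is small in $W^1$. By Lemma \ref{wente}, the operator
\[z\longmapsto(1+\triangle)z+Q(q'',z)\]
is an isomorphism $W^{1+\sigma}\to W^{\sigma-1}$ both for $\sigma=0$ and for $\sigma=3/4$. It sends $q$ to $g+q-Q(q',q)$, which lies in $L^2\subset W^{-1/4}$. Therefore $q\in W^{7/4}$.

Suppose that $q\in W^{1+s}$ with $s\geq3/4$. The product estimate shows that $Q(q,q)$ and $g$ lie in $W^{s-1/2}$. Then $q\in W^{s+3/2}$ by \eqref{harm}. By induction $q$ is smooth.
\end{proof}

\begin{lemma}\label{nash}
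There is $c>0$ such that $\|p\|_{W^1}\geq c$ for every nonzero projection $p\in\cM^1$.
\end{lemma}

\begin{proof}
Put $t=\tr(p)$, and let $p'$ be the part of $p$ with frequencies $|l|\leq N$. Then $\|p'\|_2^2=\tr(pp')\leq t\|p'\|$, so $\|p'\|_2\leq CNt$ by \eqref{bern}. Hence
\[t^{1/2}\leq CNt+N^{-1}\|p\|_{W^1}.\]
Take $N=(2Ct^{1/2})^{-1}$ if this number is at least $1$. Otherwise $\|p\|_2=t^{1/2}>1/(2C)$.
\end{proof}

\section{The Hermitian--Einstein Metrics}\label{results}

We can now state and prove the main results.

\begin{theorem}\label{main}
Let $\Theta$ be any real antisymmetric $2n\times2n$ matrix. Let $\cE$ be a holomorphic vector bundle over $A_\Theta^\infty$, with respect to any flat K\"ahler structure.
\begin{enumerate}
\item[\rm(i)] $\cE$ has a smooth Hermitian--Einstein metric if and only if it is polystable. If $\cE$ is stable, this metric is unique up to a positive scalar.
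\item[\rm(ii)] $\cE$ is semistable if and only if $\inf_H\|kK_Hk^{-1}-\mu\|=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $h_\ve$ be the solutions given by Proposition \ref{solve}. If $\cE$ is stable, Proposition \ref{destab} shows that $\osc h_\ve$ is bounded, and hence so is $\|h_\ve\|$. By Proposition \ref{one}, some sequence $h_{\ve_i}$ with $\ve_i\to0$ converges in every $C^{a,1/2}$. Its limit solves $K_H=\mu$. For a polystable bundle, take the direct sum of such metrics.

Conversely, suppose that a Hermitian--Einstein metric exists. By \eqref{gauge} we may assume that $K=\mu$. Then \eqref{deg} reads
\[\deg q=\mu\rk q-\|Dq\|_2^2.\]
So $\mu(q)\leq\mu$, with equality exactly when $q$ belongs to the $*$-algebra
\[\mathcal P=\{x\in e\cM^1e:\ D_jx=\bar D_jx=0\text{ for all }j\}.\]
The flat derivatives of $x\in\mathcal P$ are commutators of $x$ with smooth elements. Hence $x$ is smooth and $\|x\|_{W^1}\leq C\|x\|_2$. By compactness, $\mathcal P$ is finite dimensional. Write $1$ as a finite sum of orthogonal minimal projections of $\mathcal P$. This splits $\cE$ into holomorphic bundles with mean curvature $\mu$. Each of them is stable, by minimality and the equality case above.

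If $K_H=K=\mu$, then \eqref{I} with $f(x)=x$ forces $\nu=0$. Thus $h\in\mathcal P$. For stable $\cE$ the algebra $\mathcal P$ contains no proper projection, so $h$ is a scalar. This proves (i).

Let $\cE$ be semistable. If $\ve_i\osc h_{\ve_i}\geq c>0$ along a sequence $\ve_i\to0$, then Proposition \ref{destab} gives a weak subbundle of slope greater than $\mu$, which is impossible. Hence, along the solutions, $\|kK_Hk^{-1}-\mu\|=\ve\|h_\ve\|\to0$. Conversely, applying \eqref{deg} to $\bn'$ gives $\mu(q)\leq\mu+\|kK_Hk^{-1}-\mu\|$ for all proper $q$ and all $H$. This proves (ii).
\end{proof}

For $x\in\cB$ write $x^\circ=x-\tr(x)/r$. The {\it discriminant} of $\cE$ is
\[\operatorname{disc}(\cE)=\sum_{i,j}\tr\big((F^H_{i\bar j})^\circ(F^H_{j\bar i})^\circ\big)-\tr\big((K_H^\circ)^2\big).\]
For $\Theta=0$ and $n\geq2$ it is a positive multiple of $\int(2rc_2-(r-1)c_1^2)\wedge\varpi^{n-2}$, where $\varpi$ is the K\"ahler form.

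\begin{corollary}\label{bog}
The discriminant does not depend on $H$. It is nonnegative if $\cE$ is semistable. For polystable $\cE$ it vanishes if and only if the Hermitian--Einstein connection has constant scalar valued curvature.
\end{corollary}

\begin{proof}
By \eqref{KH}, the numbers $\tr(F^H_{i\bar j})$ do not depend on $H$. With $u=H^{-1}\dot H$ we have $\dot F^H_{i\bar j}=-\bar D_jD_i^Hu$. Integrating by parts, the variation of the discriminant is
\[2\sum_{i,j}\tr\big(D_j^Hu\,(\bar D_iF^H_{i\bar j}-\bar D_jF^H_{i\bar i})\big).\]
This vanishes by the Jacobi identity, because $[\bn_i,\bn_j]$ is a scalar. After conjugation by $k$,
\[\operatorname{disc}(\cE)=\sum_{i,j}\|(F'_{i\bar j})^\circ\|_2^2-\|K'-\mu\|_2^2.\]
The remaining assertions follow from Theorem \ref{main}.
\end{proof}

\begin{theorem}\label{surf}
Suppose that $n=2$ and $\Theta$ is badly approximable, or that $n=1$.
\begin{enumerate}
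\item[\rm(i)] $\cE$ is stable if and only if every nonzero proper holomorphic subbundle has slope less than $\mu$.
\item[\rm(ii)] Every holomorphic bundle $\cE$ has a finite filtration
\[0=\cE_0\subset\cE_1\subset\dots\subset\cE_N=\cE\]
by holomorphic subbundles, whose successive quotients are stable and have nonincreasing slopes. In particular, each of these quotients has a Hermitian--Einstein metric.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) follows from Propositions \ref{orth} and \ref{smooth}.

For (ii), suppose first that $q_i$ are subbundles which are bounded in $W^1$. A subsequence converges in $L^2$, and weakly in $W^1$, to a projection $q$. The equations $(1-q_i)\bar D_jq_i=0$ pass to the limit, so $q$ is a weak subbundle. It is smooth by Proposition \ref{smooth}, and $\deg q\geq\limsup\deg q_i$ by \eqref{deg}.

By \eqref{deg}, slopes of subbundles are at most $\|K\|$, and the subbundles of slope at least $\mu$ satisfy $\|q\|_{W^1}^2\leq C\rk q$. By Lemma \ref{nash} their ranks are bounded below. So there is a nonzero subbundle of maximal slope, and among these there is one of minimal rank. Call it $\cE_1$. It is stable by (i). We repeat the construction in $\cE/\cE_1$, and continue. This gives subbundles with projections $q_1<q_2<\cdots$. The successive quotients are stable, and their slopes satisfy $\mu_1\geq\mu_2\geq\cdots$ by maximality.

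Suppose that the process does not stop. By \eqref{deg} and additivity,
\[\deg(1-q_i)=\tr((1-q_i)K)+\|Dq_i\|_2^2.\]
Hence $\mu_{i+1}\geq\mu(1-q_i)\geq-\|K\|$. So the $\mu_i$ are bounded, $\deg q_i$ converges, and the $q_i$ are bounded in $W^1$. Their supremum $q$ is a subbundle. By the maximality of $\mu_{i+1}$,
\[\deg q-\deg q_i\leq\mu_{i+1}\rk(q-q_i)\longrightarrow0.\]
By \eqref{deg} this gives $\|Dq\|_2\geq\lim\|Dq_i\|_2$. Hence $q_i\to q$ strongly in $W^1$. But each $q-q_i$ is a nonzero projection, which contradicts Lemma \ref{nash}.
\end{proof}

\begin{remark}
For $\Theta=0$, Theorem \ref{main} combined with the regularity theorem of \cite{UY} is the classical correspondence on a complex torus. Theorem \ref{surf}(ii), on the other hand, fails for $\Theta=0$ and $n=2$. Let $L$ be an ample line bundle on an abelian surface, and let $\mathcal I$ be the ideal sheaf of a point. The Serre construction gives a vector bundle $E$ with
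\[0\to L\to E\to\mathcal I\to0.\]
Its maximal destabilizing subsheaf $L$ is not a subbundle. A badly approximable deformation rules out such point singularities.
\end{remark}

\appendix
\section{A Bernstein Inequality for Badly Approximable $\Theta$}

We use the large sieve inequality in $d$ variables \cite{Hu}. If the points $t_a\in\mathbb R^d/\mathbb Z^d$ are at mutual distance at least $\delta$, then for $N\geq1$
\[\sum_a\Big|\sum_{|l|\leq N}c_l\,e^{2\pi i\,l\cdot t_a}\Big|^2\leq C_d(N+\delta^{-1})^d\sum_l|c_l|^2.\]
Summing over an orthonormal basis, one sees that the same holds for coefficients $c_l$ in a Hilbert space.

\begin{lemma}\label{sieve}
If $\Theta$ is badly approximable, then $\|x\|\leq CN^{n/2}\|x\|_2$ for all $N\geq1$ and all $x=\sum_{|l|\leq N}\hat x(l)U^l$.
\end{lemma}

\begin{proof}
For matrices we argue entry by entry, so let $m=1$. Let $\xi$ be a unit vector in a faithful representation of $A_\Theta$. Expand one factor of $\langle x\xi,x\xi\rangle$ and apply the Cauchy--Schwarz inequality:
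\[\|x\xi\|^4\leq\|x\|_2^2\sum_{|a|\leq N}|\langle U^a\xi,x\xi\rangle|^2\leq\|x\|_2^2\sum_{|a|\leq N}\|U^{-a}x^*U^a\xi\|^2.\]
The commutation relations give
\[U^{-a}x^*U^a\xi=\sum_{|l|\leq N}e^{-2\pi i\,l\cdot\Theta a}\,\overline{\hat x(l)}\,U^{-l}\xi.\]
The points $-\Theta a$ with $|a|\leq N$ are at mutual distance at least $c/(2N)$ modulo $\mathbb Z^{2n}$. By the large sieve, the sum over $a$ is at most $CN^{2n}\|x\|_2^2$. Hence $\|x\|^4\leq CN^{2n}\|x\|_2^4$.
\end{proof}

\end{document}
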